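# Approximating Hilbert space by non-reflexive spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a Banach space $X$ let $d_n(X)$ be the largest Banach–Mazur distance from Euclidean space among the $n$-dimensional subspaces of $X$. It is known that $d_n(X)$ grows at least logarithmically if $X$ is non-reflexive. We show that logarithmic growth does occur, which answers a question of Pisier, and we determine the best constant: every non-reflexive $X$ satisfies $d_n(X)\ge \frac2\pi\log n$, while there is a separable space $V$ with non-separable dual for which $d_n(V)=\frac2\pi\log n+O(\log\log n)$. More generally, $(\log n)^k$ is the least possible order of growth when the $k$-th iterate of the quotient $X^{**}/X$ is non-zero. In contrast, a space which has type 2 and cotype $q$ for every $q>2$ must be superreflexive.

## Introduction

Let $X$ be a Banach space and let $d$ denote the Banach–Mazur distance. The numbers
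$$d_n(X)=\sup\{d(F,\ell_2^{\dim F}) : F\subset X,\ \dim F\le n\}$$
measure how fast $X$ departs from Hilbert space. They never exceed $\sqrt n$, and they are bounded exactly when $X$ is isomorphic to a Hilbert space. Slow growth is enough for reflexivity, since James' triangular systems force $d_n(X)$ to be at least of order $\log n$ in every non-reflexive space. Pisier [P3] asked whether this is sharp: is there a non-reflexive space with $d_n(X)=O(\log n)$?

The classical non-reflexive spaces contain the spaces $\ell_1^n$ uniformly, so they are as far from this as possible. James [J2] found a non-reflexive space of type 2. Pisier and Xu [PX] then used real interpolation between the sequences of bounded variation and $\ell_\infty$ to obtain, for each given $q>2$, a non-reflexive space of type 2 and cotype $q$. The space in the middle of their scale has type $2-\varepsilon$ and cotype $2+\varepsilon$ for every $\varepsilon>0$. This gives $d_n=n^{o(1)}$, and we know of no better earlier estimate. Higher degrees of non-reflexivity were introduced by Davis, Johnson and Lindenstrauss [DJL] through the spaces
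$$R(X)=X^{**}/X,\qquad R^{k+1}(X)=R(R^k(X)),$$
and were studied further in [F], [PX] and [LS].

This paper determines how close to Hilbert space a non-reflexive space can be. Section 1 contains the obstructions. We keep track of the constant $2/\pi$ in the known logarithmic lower bound, and show that each passage to the bidual quotient costs another logarithm. We also prove that the dependence on $q$ in the Pisier–Xu examples is unavoidable: type 2 together with cotype $q$ for all $q>2$ implies superreflexivity (Corollary 1.5). Section 2 studies a function space version $V$ of the middle Pisier–Xu space, with a particular choice of norm. Our main result (Theorem 2.5) is that
$$d_n(V)=\frac2\pi\log n+O(\log\log n).$$
Thus Pisier's question has a positive answer, and even the constant in the lower bound is attained. Theorem 2.4 shows that the type 2 and cotype 2 constants of $V$ on $n$ vectors both have order $\sqrt{\log n}$. It also identifies $(\log n)^k$ as the minimal growth of $d_n(X)$ when $R^k(X)\neq0$.

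## 1. Lower estimates

This section expresses $d_n(X)$ through the action of scalar matrices on $\ell_2^n(X)$, and derives the restrictions that non-reflexivity places on this action and on the type and cotype constants.

Spaces are real unless we say otherwise, and logarithms are natural. We write $|\cdot|$ for the Euclidean norm and $C$ for absolute constants, which may vary from line to line. Background on the local theory is found in [TJ]. An $n\times n$ matrix $A=(a_{ij})$ acts on $\ell_2^n(X)$ by $A_X(x_j)=(\sum_j a_{ij}x_j)_i$. Put
$$h_n(X)=\sup\{\|A_X\| : \|A:\ell_2^n\to\ell_2^n\|\le1\}.$$
This is non-decreasing in $n$, and $h_n(X^*)=h_n(X)$.

We need the Hilbert space factorization criterion and the sparsification theorem of Batson, Spielman and Srivastava.

**Lemma 1.1.** (i) [P2, Thm. 2.4] A finite-dimensional space $F$ satisfies $d(F,\ell_2^{\dim F})\le D$ if and only if $\sum\|y_j\|^2\le D^2\sum\|x_i\|^2$ for all finite families in $F$ such that $\sum f(y_j)^2\le\sum f(x_i)^2$ for every $f\in F^*$.

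(ii) [BSS] Given $v_1,\dots,v_M\in\mathbb R^r$ and $0<\varepsilon<1$, there are weights $s_i\ge0$, at most $\lceil r/\varepsilon^2\rceil$ of them non-zero, such that
$$(1-\varepsilon)^2\sum\langle v_i,\xi\rangle^2\le\sum s_i\langle v_i,\xi\rangle^2\le(1+\varepsilon)^2\sum\langle v_i,\xi\rangle^2,\qquad \xi\in\mathbb R^r.$$

The sequences $h_n$ and $d_n$ are known to be equivalent. We require a form of this fact which preserves the leading constant.

**Proposition 1.2.** Let $0<\varepsilon<1$ and $N=\lceil(n+1)/\varepsilon^2\rceil$. Then
$$h_n(X)\le d_n(X)\le\Big(\frac{1+\varepsilon}{1-\varepsilon}\Big)^2h_N(X).$$

**Proof.** The first inequality holds because $n$ vectors span a space of dimension at most $n$, and $h_n=1$ for Hilbert spaces.

Let $F\subset X$ with $\dim F\le n$, and let $(x_i)$ and $(y_j)$ be as in Lemma 1.1.i. Apply Lemma 1.1.ii to the vectors $(x_i,\|x_i\|)\in F\oplus\mathbb R$. Let $x'_1,\dots,x'_N$ list the non-zero vectors $\sqrt{s_i}\,x_i$, with zeros added if necessary. Obtain $y'_1,\dots,y'_N$ from $(y_j)$ in the same way. With $\rho=(1+\varepsilon)/(1-\varepsilon)$ we have
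$$\sum f(y'_j)^2\le\rho^2\sum f(x'_i)^2,\qquad f\in F^*.$$
Hence the map $(f(x'_i))_i\mapsto(f(y'_j))_j$ is well defined and extends to a matrix $A$ of norm at most $\rho$, and $(y'_j)=A_X(x'_i)$. The last coordinate of $F\oplus\mathbb R$ gives
$$(1-\varepsilon)^2\sum\|y_j\|^2\le\sum\|y'_j\|^2\le\rho^2h_N(X)^2(1+\varepsilon)^2\sum\|x_i\|^2 .$$
Now use Lemma 1.1.i. □

Let $\|B\|_1$ be the trace norm of a matrix $B$, that is, the maximum of $\sum u_{ij}b_{ij}$ over the orthogonal matrices $(u_{ij})$. Let $\Sigma_n$ be the $n\times n$ matrix whose $(k,j)$ entry is $1$ for $j\le k$ and $-1$ for $j>k$. Define the orthogonal map $Z$ by $Ze_j=e_{j+1}$ for $j<n$ and $Ze_n=-e_1$. Then $\Sigma_n=I+Z+\dots+Z^{n-1}=2(I-Z)^{-1}$. The eigenvalues of $Z$ are the $n$-th roots of $-1$, so
$$\|\Sigma_n\|_1=\sum_{l=1}^n\frac1{\sin\frac{(2l-1)\pi}{2n}}\ge\frac{4n}\pi\sum_{l\le n/2}\frac1{2l-1}\ge\frac2\pi\,n\log n. \tag{1.1}$$

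Part (i) below is the known lower bound (see [P3]) with an explicit constant. Part (ii) uses triangular systems of the kind considered in [DJL].

**Proposition 1.3.** (i) If $X$ is not superreflexive, then $h_n(X)\ge\frac2\pi\log n$ for all $n$.

(ii) For every Banach space $X$ and all $m,n$ we have $h_{mn}(X)\ge\frac15(\log m)\,h_n(R(X))$.

**Proof.** (i) Let $\varepsilon>0$. By the theorem of James and Schäffer–Sundaresan ([J1], [SS], see also [Be, Part 4]) there are $x_1,\dots,x_n\in B_X$ such that
$$\|x_1+\dots+x_k-x_{k+1}-\dots-x_n\|>n-\varepsilon,\qquad 1\le k\le n.$$
Let $f_k\in B_{X^*}$ norm the $k$-th of these sums. The matrix $(f_k(x_j))$ is then entrywise within $\varepsilon$ of $\Sigma_n$. Moreover $\sum u_{kj}f_k(x_j)\le nh_n(X)$ for every orthogonal $(u_{kj})$. Let $\varepsilon\to0$ and apply (1.1).

(ii) We may assume that $R(X)\ne0$. Let $A$ be a non-zero $n\times n$ contraction, and put $Y=\ell_2^n(X)$ and $S=A_X$. Under the isometry $R(Y)=\ell_2^n(R(X))$, the operator induced by $S^{**}$ on $R(Y)$ is $A_{R(X)}$. So for $0<\rho<\|A_{R(X)}\|$ there are $z\in B_{Y^{**}}$ and $\varphi\in B_{Y^{***}}$ with $\varphi_{|Y}=0$ and $\varphi(S^{**}z)=\rho$.

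Use Goldstine's theorem to choose $f_1,y_1,\dots,f_m,y_m$ in this order, with $f_t\in B_{Y^*}$ and $y_t\in B_Y$. Take $f_t$ close to $\varphi$ on $S^{**}z$ and on $Sy_s$ for $s<t$. Then take $y_t$ close to $z$ on $S^*f_1,\dots,S^*f_t$. In this way $(f_t(Sy_s))$ can be made arbitrarily close to $\rho\Delta$, where $\Delta_{ts}=1$ for $t\le s$ and $\Delta_{ts}=0$ otherwise.

If $U=(u_{ts})$ is orthogonal, then $U\otimes A$ is a contraction, so $\sum u_{ts}f_t(Sy_s)\le mh_{mn}(X)$. Thus $\rho\|\Delta\|_1\le mh_{mn}(X)$. The trace gives $\|\Delta\|_1\ge m$. Since $2\Delta^{t}-\Sigma_m$ is the matrix of ones, (1.1) gives $\|\Delta\|_1\ge m(\frac1\pi\log m-\frac12)$. Averaging these bounds with weights $\frac13$ and $\frac23$ yields $\|\Delta\|_1\ge\frac{2}{3\pi}m\log m\ge\frac15m\log m$. □

We next consider type and cotype separately. Let $(g_i)$ be independent standard Gaussian variables. Let $\alpha_n(X)$ and $\beta_n(X)$ be the least constants such that
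$$\beta_n(X)^{-2}\sum_{i=1}^n\|x_i\|^2\le\mathbb E\Big\|\sum_{i=1}^ng_ix_i\Big\|^2\le\alpha_n(X)^2\sum_{i=1}^n\|x_i\|^2$$
for all $x_1,\dots,x_n\in X$. Gaussian measure is rotation invariant, and every contraction is a convex combination of orthogonal matrices. Hence, as in [K],
$$h_n(X)\le\alpha_n(X)\beta_n(X). \tag{1.2}$$
So the product $\alpha_n\beta_n$ is at least logarithmic in a non-reflexive space. The next result shows that, close to Hilbert space, each factor has to carry essentially half of this growth. Let $K_q(X)$ be the least $K$ such that $(\sum\|x_i\|^q)^{1/q}\le K(\mathbb E\|\sum\pm x_i\|^2)^{1/2}$ for all finite families in $X$.

**Theorem 1.4.** Assume that $X$ is not superreflexive.

(i) If $X$ has cotype $q$ for every $q>2$, then
$$\alpha_{2^L}(X)\ge\frac{L^{1/q}}{4K_q(X)},\qquad L\in\mathbb N,\ q>2.$$

(ii) If $X$ has type $p$ for every $p<2$, then $\inf_{n\ge2}\beta_n(X)(\log n)^{-1/q}>0$ for every $q>2$.

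**Proof.** (i) Brunel and Sucheston [BS] provide a space $Y$, finitely representable in $X$, with an equal signs additive basis $(e_j)$. We use two properties of such a basis. The norm of a finite sum $\sum a_je_j$ is unchanged when zeros are inserted into the sequence of coefficients. It does not increase when two adjacent coefficients are replaced by their sum. The type and cotype constants of $Y$ are at most those of $X$.

Put $u_j=e_{2j-1}-e_{2j}$. Deleting terms from $\sum a_ju_j$ does not increase the norm, so a change of signs increases it by a factor of at most 2. Set
$$\phi(m)=\|u_1+\dots+u_m\|,\qquad w_k=2^{-k}\phi(2^k)^2 .$$
For each $r>2$ we have $m^{1/r}\phi(1)\le2K_r(X)\phi(m)$, and therefore
$$\liminf_{k\to\infty} w_k^{1/k}\ge1. \tag{1.3}$$

Fix $n=2^L$ and $m=2^k$. Define $\Psi:\mathbb R^n\to Y$ by
$$\Psi a=\sum_{s=0}^{2m-1}(-1)^s\sum_{i=1}^na_ie_{sn+i}.$$
Each coordinate vector is mapped to a vector of norm $\phi(m)$. Thus $g=(g_1,\dots,g_n)$ satisfies
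$$\mathbb E\|\Psi g\|^2\le\alpha_n(X)^2\,nm\,w_k. \tag{1.4}$$

Expand $g$ in the orthonormal Haar basis of $\mathbb R^n$, and write $g=g^{(0)}+\dots+g^{(L)}$. Here $g^{(0)}$ is the constant part, and for $l\ge1$ the term $g^{(l)}$ comes from the $2^{l-1}$ Haar vectors whose supports have length $2^{1-l}n$. These terms are independent and symmetric. In $\Psi g^{(l)}$, add up the coefficients over each half of each Haar support, in each of the $2m$ blocks. This gives
$$\|\Psi g^{(l)}\|\ge\tfrac12(2^{1-l}n)^{1/2}\Big\|\sum_{j=1}^{2^lm}\gamma_ju_j\Big\|\ge\tfrac14(2^{1-l}n)^{1/2}\Big\|\sum_{j=1}^{2^lm}|\gamma_j|u_j\Big\|,$$
where the $\gamma_j$ are standard Gaussian variables (not independent). As $\mathbb E|\gamma_j|=\sqrt{2/\pi}$, Jensen's inequality yields
$$\mathbb E\|\Psi g^{(l)}\|^2\ge\frac{nm}{4\pi}\,w_{k+l},\qquad 1\le l\le L. \tag{1.5}$$
By Hölder's inequality, cotype $q$, independence and symmetry,
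$$\sum_{l=1}^L\mathbb E\|\Psi g^{(l)}\|^2\le L^{1-2/q}K_q(X)^2\,\mathbb E\|\Psi g\|^2 .$$
Together with (1.4) and (1.5) this shows that for every $k\ge0$
$$\frac1L\sum_{l=1}^Lw_{k+l}\le\rho\,w_k,\qquad\text{where }\rho=4\pi K_q(X)^2\alpha_n(X)^2L^{-2/q}.$$
If $\rho<1$, we find $0=k_0<k_1<\dots$ with $k_j\le jL$ and $w_{k_j}\le\rho^jw_0\le\rho^{k_j/L}w_0$. This contradicts (1.3). Hence $\rho\ge1$, which proves (i).

(ii) The dual $X^*$ is not superreflexive and has cotype $q$ for every $q>2$. Since $X$ has non-trivial type, it is $K$-convex [P1]. Consequently $\alpha_n(X^*)\le K\beta_n(X)$ for all $n$, where $K$ is the Gaussian $K$-convexity constant of $X$ (see [TJ]). Apply (i) to $X^*$. □

The sequence $\alpha_n(X)$ is bounded if $X$ has type 2, and $\beta_n(X)$ is bounded if $X$ has cotype 2. We obtain the following.

**Corollary 1.5.** A Banach space is superreflexive if it has type 2 and cotype $q$ for every $q>2$, or if it has cotype 2 and type $p$ for every $p<2$.

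## 2. Local properties of $V(E)$

This section constructs spaces for which the estimates of section 1 are sharp. We first obtain the correct orders of growth by an argument that allows vector values. The constant $2/\pi$ requires a different method, which is given afterwards.

Let $E$ be a Banach space. Let $D_N(E)$ consist of the 1-periodic functions $x:\mathbb R\to E$ that are constant on each interval $[j2^{-N},(j+1)2^{-N})$, and put $D(E)=\bigcup_N D_N(E)$. Write $\operatorname{var}(x)$ for the sum of the norms of the jumps of $x$ on the circle $\mathbb R/\mathbb Z$. For $c>0$ define
$$\operatorname{var}_c(x)=\inf\{\operatorname{var}(y):y\in D(E),\ \|x-y\|_\infty\le c\},\qquad \|x\|^2=\int_0^\infty\operatorname{var}_c(x)\,dc. \tag{2.1}$$
The integrand is bounded and non-increasing, and it vanishes for $c\ge\|x\|_\infty$. It is convex and even in $x$, and $\operatorname{var}_{\lambda c}(\lambda x)=\lambda\operatorname{var}_c(x)$ for $\lambda>0$. Hence $\|x\|^2$ is convex and homogeneous of degree 2, so $\|\cdot\|$ is a seminorm.

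We will repeatedly use the elementary facts
$$\sum_{j=1}^r\big(\|x(t_j)-x(t_{j-1})\|-2c\big)_+\le\operatorname{var}_c(x),\qquad t_0<\dots<t_r\le t_0+1, \tag{2.2}$$
$$4\int_0^\infty(s-2c)_+\,dc=s^2\quad(s\ge0),\qquad\sum_{k\in\mathbb Z}2^ka\operatorname{var}_{2^ka}(x)\le2\|x\|^2\quad(a>0). \tag{2.3}$$
They imply that $\|x(t)-x(s)\|\le\sqrt2\,\|x\|$ for all $s,t$. Thus the seminorm vanishes exactly on the constants. If $u\in E$ and $I$ is a proper arc with dyadic endpoints, then $\operatorname{var}_c(u1_I)=2(\|u\|-2c)_+$, so that $\|u1_I\|=\|u\|/\sqrt2$.

Let $V(E)$ be the completion of $D(E)$ modulo the constants, and put $V=V(\mathbb R)$. A contraction on $E$, applied pointwise, defines a contraction on $V(E)$.

Formula (2.1) is a form of the real interpolation norm with parameters $(\frac12,2)$ between the variation and the supremum norm. On sequences it is equivalent to a norm studied in [PX]. Related vector-valued norms appear in [F] and [LS], and for scalar functions $\operatorname{var}_c$ is a version of the truncated variation, see [Lo]. The proof of part (i) below follows the corresponding argument in [LS].

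**Proposition 2.1.** (i) $E$ embeds isometrically into $R(V(E))$.

(ii) $V$ is separable and $V^*$ is not.

**Proof.** (i) Take strictly monotone sequences of dyadic numbers $a_j\uparrow\frac13$ and $b_j\downarrow\frac13$ in $(0,1)$. For $u\in E$ let $Tu\in V(E)^{**}$ be the weak$^*$ limit of $\sqrt2\,u1_{[0,a_j)}$ along a fixed free ultrafilter. Then $T$ is a linear contraction.

Let $u^*\in B_{E^*}$ norm $u$, and put $f_i(x)=u^*(x(a_i)-x(b_i))/\sqrt2$. Then $\|f_i\|\le1$ and $Tu(f_i)=\|u\|$. The functions in $D(E)$ are constant near $\frac13$, so $f_i\to0$ pointwise on $V(E)$. Hence $\operatorname{dist}(Tu,V(E))=\|u\|$.

(ii) Separability is clear. The functionals $x\mapsto x(t)-x(0)$, $0<t<1$, are at mutual distance $\sqrt2$. □

The next lemma records the usual stopping time approximation for variation spaces, cf. [PX].

**Lemma 2.2.** Let $x\in D(E)$.

(i) For each $c>0$ there are $0=t_0<\dots<t_r<1$, where $r\ge0$, such that $\|x(t_j)-x(t_{j-1})\|>c$ for $1\le j\le r$ and
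$$\operatorname{var}_c(x)\le2\sum_{j=1}^r\|x(t_j)-x(t_{j-1})\|.$$

(ii) There is a finite decomposition $x=x(0)+\sum_{k\in\mathbb Z}\sum_{I\in\mathcal I_k}u_{k,I}1_I$, where each $\mathcal I_k$ consists of disjoint intervals with dyadic endpoints, such that
$$\|u_{k,I}\|\le3\cdot2^k,\qquad\sum_k4^k\,\#\mathcal I_k\le20\|x\|^2 .$$

**Proof.** (i) Let $t_{j+1}$ be the first $t\in(t_j,1)$ with $\|x(t)-x(t_j)\|>c$. Stop at $t_r$, $r=r(c)$, when there is no such point. Let $x_{[c]}$ equal $x(t_j)$ on $[t_j,t_{j+1})$, where $t_{r+1}=1$. Then $\|x-x_{[c]}\|_\infty\le c$. The norm of the jump of $x_{[c]}$ at 1 is at most the sum of the norms of its other jumps, and (i) follows.

(ii) By (2.2) we have $c\,r(c)\le2\operatorname{var}_{c/4}(x)$, so (2.3) gives $\sum_k4^kr(2^k)\le16\|x\|^2$. Note that $x_{[c]}=x$ for small $c$ and $x_{[c]}=x(0)$ for large $c$. The difference $x_{[2^k]}-x_{[2^{k+1}]}$ is bounded by $3\cdot2^k$, vanishes at 0, and has at most $r(2^k)+r(2^{k+1})$ jumps in $(0,1)$. Let $\mathcal I_k$ consist of the maximal subintervals of $[0,1)$ on which it is a non-zero constant. □

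An $n$-tuple $x_1,\dots,x_n\in D(E)$ can also be regarded as a single function $\mathbf x\in D(\ell_2^n(E))$. The two resulting norms are close to each other.

**Proposition 2.3.** Let $n\ge2$, and let $\|\mathbf x\|$ denote the norm in $V(\ell_2^n(E))$.

(i) $\displaystyle (C\log n)^{-1}\sum_i\|x_i\|^2\le\|\mathbf x\|^2\le C\log n\sum_i\|x_i\|^2.$

(ii) If $E=\mathbb R$, then $C^{-1}\|\mathbf x\|^2\le\mathbb E\|\sum_i g_ix_i\|^2\le C\|\mathbf x\|^2$.

**Proof.** (i) Fix $c>0$ and put $c'=c/(8\sqrt n)$. For $\xi\in\mathbb R_+^n$ let
$$\psi(\xi)=\sum_i\int_{c'}^c(\xi_i-2s)_+\,ds .$$
If $|\xi|=c$, then $\psi(\xi)\ge c^2/4-c'\sqrt n\,c=c^2/8$ by (2.3). Since $\psi$ is convex and $\psi(0)=0$, we get $|\xi|\le8\psi(\xi)/c$ whenever $|\xi|\ge c$. Apply this to the vectors $(\|x_i(t_j)-x_i(t_{j-1})\|)_i$, where the $t_j$ are given by Lemma 2.2.i for $\mathbf x$. By (2.2),
$$\operatorname{var}_c(\mathbf x)\le\frac{16}c\int_{c'}^c\sum_i\operatorname{var}_s(x_i)\,ds .$$
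Integration in $c$ gives $\|\mathbf x\|^2\le16\log(8\sqrt n)\sum\|x_i\|^2$.

For the other inequality decompose $\mathbf x$ as in Lemma 2.2.ii. If $\tau_k\ge0$ and $\sum_k\tau_k\le c$, then for any vectors $v_{k,I}$ in a Banach space
$$\operatorname{var}_c\Big(\sum_k\sum_{I\in\mathcal I_k}v_{k,I}1_I\Big)\le2\sum_k\sum_{I\in\mathcal I_k}(\|v_{k,I}\|-\tau_k)_+ . \tag{2.4}$$
This is seen by shortening each $v_{k,I}$ to length $(\|v_{k,I}\|-\tau_k)_+$. Put $L=1+\log_2(12\sqrt n)$ and choose
$$\tau_k(c)=\begin{cases}3\cdot2^k,&2^k\le c/12,\\ c/(2L),&c/12<2^k\le c\sqrt n,\\0,&2^k>c\sqrt n.\end{cases}$$
The middle range contains at most $L$ indices, so $\sum_k\tau_k(c)\le c$. For $u_{k,I}=(u_1,\dots,u_n)$ we have
$$\sum_i\int_0^\infty(\|u_i\|-\tau_k(c))_+\,dc\le\frac{2^k}{\sqrt n}\sum_i\|u_i\|+L\sum_i\|u_i\|^2\le(3+9L)4^k .$$
Applying (2.4) to each coordinate gives $\sum\|x_i\|^2\le40(3+9L)\|\mathbf x\|^2$.

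(ii) Put $G=\sum g_ix_i$. Take the points $t_j$ of Lemma 2.2.i for $\mathbf x$, and let $\rho_j=|\mathbf x(t_j)-\mathbf x(t_{j-1})|>c$. By (2.2),
$$\mathbb E\operatorname{var}_c(G)\ge\sum_j\mathbb E(\rho_j|g_1|-2c)_+\ge\tfrac12\,\mathbb E(|g_1|-2)_+\,\operatorname{var}_c(\mathbf x).$$
Integration gives the first inequality.

For the second, use (2.4) with $v_{k,I}=\langle g,u_{k,I}\rangle$. Take $\tau_k(c)=\frac14\sqrt{2^kc}$ if $2^k\le c$, and $\tau_k(c)=0$ otherwise. Again $\sum_k\tau_k(c)\le c$, and for real $v$
$$\int_0^\infty(|v|-\tau_k(c))_+\,dc\le2^k|v|+\tfrac{16}3\,2^{-k}|v|^3 .$$
For $v=v_{k,I}$ the right side has expectation at most $C4^k$. Sum over $k$ and $I$. □

Define $V_0=\mathbb R$ and $V_{k+1}=V(V_k)$. These spaces are separable, and $V_1=V$.

**Theorem 2.4.** (i) For each $k\ge1$ there is a constant $C_k$ such that $d_n(X)\ge C_k^{-1}(\log n)^k$ whenever $R^k(X)\ne0$, while
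$$R^k(V_k)\ne0\qquad\text{and}\qquad d_n(V_k)\le C_k(\log n)^k,\quad n\ge2.$$

(ii) Both $\alpha_n(V)$ and $\beta_n(V)$ lie between $C^{-1}\sqrt{\log n}$ and $C\sqrt{\log n}$ for $n\ge2$.

**Proof.** (i) If $R^k(X)\ne0$, then $k$ applications of Proposition 1.3.ii give $h_{m^k}(X)\ge(\frac15\log m)^k$. Take $m=\lfloor n^{1/k}\rfloor$, and use $d_n(X)\ge1$ for small $n$.

An isomorphic embedding of $Y$ into $Z$ induces an isomorphic embedding of $R(Y)$ into $R(Z)$, see [GST, Prop. 1.4.i]. By Proposition 2.1 it follows that $R^k(V_k)$ embeds into $R^{k+1}(V_{k+1})$. So all these spaces are non-zero.

An $n\times n$ contraction acts on $V(\ell_2^n(E))$ with norm at most $h_n(E)$. Proposition 2.3.i therefore implies
$$h_n(V(E))\le C(\log n)\,h_n(E).$$
Iterate this and apply Proposition 1.2 with $\varepsilon=\frac12$.

(ii) The upper bounds follow from the two parts of Proposition 2.3. The lower bounds then follow from (1.2) and Proposition 1.3.i. □

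Part (ii) shows that the limiting exponent $\frac12$ in Theorem 1.4 is the right one. We now come to the main result, which says that $V$ is asymptotically as close to Hilbert space as a non-reflexive space can be.

**THEOREM 2.5.** The non-reflexive space $V$ satisfies
$$\frac2\pi\log n\le d_n(V)\le\frac2\pi\log n+C\log\log n,\qquad n\ge3. \tag{2.5}$$

**Proof.** The left inequality follows from Propositions 1.2, 1.3.i and 2.1. For the right one it is enough to prove the same bound for $h_n(V)$, since Proposition 1.2 can then be applied with $\varepsilon=1/(2\log n)$.

By density we may work in a fixed $D_N(\mathbb R)$, whose elements we view as functions on the cyclic group $\mathbb Z/2^N\mathbb Z$. Sampling an approximant at the points $j2^{-N}$ shows that the infimum in (2.1) can be taken over $D_N(\mathbb R)$, where it is attained. For each $x$ and $c$ fix $x^c\in D_N(\mathbb R)$ with
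$$\|x-x^c\|_\infty\le c,\qquad\operatorname{var}(x^c)=\operatorname{var}_c(x),$$
choosing $x^c=0$ when $c\ge\|x\|_\infty$. For an $n$-tuple $\mathbf x=(x_i)$ put $\mathbf x^c=(x_i^c)$. Consider the bilinear form
$$[x,y]=\sum_j\big(x(j+1)-x(j)\big)y(j)=-\sum_jx(j)\big(y(j)-y(j-1)\big), \tag{2.6}$$
and put $[\mathbf x,\mathbf y]=\sum_i[x_i,y_i]$. We claim that
$$|[A\mathbf x,\mathbf y]|\le\frac4\pi\log n+C\log\log n \tag{2.7}$$
whenever $A$ is an $n\times n$ contraction, $\sum\|x_i\|^2\le1$ and $\sum\|y_i\|^2\le1$.

The theorem follows from (2.7) and an exact duality property of the norm (2.1).

**Lemma 2.6.** For each $w\in D_N(\mathbb R)$ there is $y\in D_N(\mathbb R)$ with $\|y\|\le\|w\|$ and $[w,y]=2\|w\|^2$.

**Proof of Lemma 2.6.** Write $f(c)=\operatorname{var}_c(w)$. By (2.6) and the minimax theorem,
$$f(c)=\min_{\|u\|_\infty\le c}\ \max_{\|v\|_\infty\le1}[w-u,v]=\max_{\|v\|_\infty\le1}\big([w,v]-c\operatorname{var}(v)\big).$$
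The cube $\|v\|_\infty\le1$ is a finite union of polytopes on each of which $\operatorname{var}$ is linear. So the last maximum may be taken over a finite set that does not depend on $c$. Hence $f$ is continuous and piecewise affine, and we can choose a maximizer $v_c$ which is a step function of $c$ and vanishes for large $c$. Apart from finitely many $c$,
$$\operatorname{var}(v_c)=-f'(c),\qquad[w,v_c]=f(c)-cf'(c).$$
Put $y=\int_0^\infty v_c\,dc$. Integration by parts gives $[w,y]=2\int_0^\infty f=2\|w\|^2$. The function $\int_c^\infty v_s\,ds$ is uniformly within $c$ of $y$, and its variation is at most $f(c)$. Thus $\operatorname{var}_c(y)\le f(c)$ for all $c$, and $\|y\|\le\|w\|$. □

Let $\sum\|x_i\|^2\le1$, and apply the lemma to each coordinate $w_i$ of $A\mathbf x$. By homogeneity, (2.7) shows that $2(\sum\|w_i\|^2)^{1/2}\le\frac4\pi\log n+C\log\log n$. This is the required estimate of $h_n(V)$.

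To prove (2.7) we cut the functions into pieces, each involving only a limited range of amplitudes. The first of the next two lemmas controls the cost of cutting. The second estimates one piece and is the source of the constant. We prove it last.

**Lemma 2.7.** If $0<a<b$ and $z=x^a-x^b$, then $\|z\|_\infty\le2b$, $\operatorname{var}(z)\le2\operatorname{var}_a(x)$ and
$$\|z\|^2\le\int_a^b\operatorname{var}_c(x)\,dc+2a\operatorname{var}_a(x)+2b\operatorname{var}_b(x).$$

**Proof of Lemma 2.7.** We have $\|z\|_\infty\le a+b$ and $\operatorname{var}(z)\le\operatorname{var}_a(x)+\operatorname{var}_b(x)$. Use the latter bound for $\operatorname{var}_c(z)$ when $c\le2a$. If $2a<c<a+b$, then $x^{c-a}-x^b$ is uniformly within $c$ of $z$, so $\operatorname{var}_c(z)\le\operatorname{var}_{c-a}(x)+\operatorname{var}_b(x)$. Finally $\operatorname{var}_c(z)=0$ for $c\ge a+b$. Integrate these bounds. □

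**Lemma 2.8.** Let $A$ be an $n\times n$ contraction, $n\ge2$, and let $0<a\le b$. Assume that $\|x_i\|_\infty\le b$ and $\|y_i\|_\infty\le b$ for all $i$. Put
$$S=\sum_i(\|x_i\|^2+\|y_i\|^2),\qquad W=a\sum_i(\operatorname{var}(x_i)+\operatorname{var}(y_i)),\qquad\Lambda=\log\frac{2nb^2}{a^2}.$$
Then
$$|[A\mathbf x,\mathbf y]|\le\frac2\pi\,S\log(n\Lambda^2)+C(S+W).$$

**Proof of (2.7).** Put $F(c)=\sum_i\operatorname{var}_c(x_i)$ and $G(c)=\sum_i\operatorname{var}_c(y_i)$. Both functions have integral at most 1. Let $\lambda=(\log n)^2$ and $c_k=e^{(k+\theta)\lambda}$ for $k\in\mathbb Z$, where $\theta\in[0,1]$. Set
$$\eta=\sum_k\Big(c_kF(c_k)+\frac{c_k}n\,G\Big(\frac{c_k}n\Big)+nc_k\,G(nc_k)\Big),\qquad\kappa=\sum_k\int_{c_k/n}^{nc_k}G(c)\,dc .$$
By Fubini's theorem, the mean of $\eta$ over $\theta$ is at most $3/\lambda$ and that of $\kappa$ is at most $2(\log n)/\lambda$. Fix $\theta$ such that
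$$\eta+\kappa\le5/\log n. \tag{2.8}$$

Define
$$\mathbf x_k=\mathbf x^{c_k}-\mathbf x^{c_{k+1}},\qquad\mathbf y_k=\mathbf y^{c_k/n}-\mathbf y^{nc_{k+1}}.$$
Then $\mathbf x=\sum_k\mathbf x_k$, with uniform convergence. For arbitrary $n$-tuples $\mathbf u$ and $\mathbf v$, the two expressions in (2.6) show that $|[A\mathbf u,\mathbf v]|$ is bounded by each of
$$\sqrt n\,\max_i\|v_i\|_\infty\sum_i\operatorname{var}(u_i),\qquad\sqrt n\,\max_i\|u_i\|_\infty\sum_i\operatorname{var}(v_i).$$
Take $\mathbf u=\mathbf x_k$. Use the first bound with $\mathbf v=\mathbf y-\mathbf y^{c_k/n}$ and the second with $\mathbf v=\mathbf y^{nc_{k+1}}$. This gives
$$|[A\mathbf x_k,\mathbf y-\mathbf y_k]|\le2c_kF(c_k)+2nc_{k+1}G(nc_{k+1}),$$
and therefore
$$|[A\mathbf x,\mathbf y]|\le2\eta+\sum_k|[A\mathbf x_k,\mathbf y_k]|. \tag{2.9}$$

Apply Lemma 2.8 to $\mathbf x_k$ and $\mathbf y_k$ with $a=c_k/n$ and $b=2nc_{k+1}$. Then $\Lambda=2\lambda+\log(8n^5)\le C(\log n)^2$ does not depend on $k$. By Lemma 2.7, the corresponding quantities $S_k$ and $W_k$ satisfy $\sum_kW_k\le2\eta$ and
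$$\sum_kS_k\le\sum_k\int_{c_k}^{c_{k+1}}F+\sum_k\int_{c_k/n}^{nc_{k+1}}G+4\eta\le2+\kappa+4\eta .$$
From (2.8) and (2.9) we conclude that
$$|[A\mathbf x,\mathbf y]|\le\frac2\pi\Big(2+\frac{20}{\log n}\Big)(\log n+2\log\Lambda)+C .$$
This implies (2.7). □

**Proof of Lemma 2.8.** We regard $[A\mathbf x,\mathbf y]$ as a signed area enclosed by a polygon, and bound this area by the Douglas integral [D]. The polygon is parametrized by variation, as is customary in the theory of Young integrals [Y].

We may assume that $S>0$. Put $m=2n$, and consider the closed polygon in $\mathbb R^m$ with successive vertices
$$\dots,\ (\mathbf x(j),\mathbf y(j)),\ (\mathbf x(j+1),\mathbf y(j)),\ (\mathbf x(j+1),\mathbf y(j+1)),\ \dots$$
Each coordinate $z_i$ of the sequence of vertices runs through the values of one of $x_1,\dots,y_n$, repeating every value twice. Let $z_i^c$ be obtained from the corresponding minimizer by the same repetition. Put $H(c)=\sum_{i=1}^m\operatorname{var}(z_i^c)$, so that $\int_0^\infty H=S$.

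For an edge $J$ let
$$\mu_i(J)=a\operatorname{var}(z_i;J)+\sum_{k\ge0}2^ka\operatorname{var}(z_i^{2^ka};J), \tag{2.10}$$
where $\operatorname{var}(\cdot\,;J)$ is the variation on $J$. By (2.3), the sum of these numbers over all $i$ and $J$ is at most $W+2S$. We can therefore assign to each edge $J$ a parameter interval of length greater than $\sum_i\mu_i(J)$, in such a way that the total length is $\ell=W+3S$.

Extend all the $z_i$ and $z_i^c$ affinely over these intervals, and then $\ell$-periodically to $\mathbb R$. We still have $|z_i-z_i^c|\le c$ everywhere. Formula (2.10) now makes sense for any interval $J=[t,t+h]$, and $\sum_i\mu_i(J)\le h$.

Write $z=(z_i)=(P,Q)$, where $P$ and $Q$ take values in $\mathbb R^n$. The choice of the vertices gives
$$[A\mathbf x,\mathbf y]=\int_0^\ell\langle AP'(t),Q(t)\rangle\,dt .$$
Expand $z(t)=\sum_{k\in\mathbb Z}\hat z_ke^{i\xi_kt}$, where $\xi_k=2\pi k/\ell$, and put $\Phi(h)=\int_0^\ell|z(t+h)-z(t)|^2dt$. Parseval's formula and the identity $\int_0^\infty2(1-\cos\xi h)h^{-2}dh=\pi|\xi|$ yield
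$$|[A\mathbf x,\mathbf y]|\le\ell\sum_k|\xi_k||\hat P_k||\hat Q_k|\le\frac\ell2\sum_k|\xi_k||\hat z_k|^2=\frac1{2\pi}\int_0^\infty\Phi(h)\frac{dh}{h^2}. \tag{2.11}$$

Fix $J=[t,t+h]$ and put $r_i=|z_i(t+h)-z_i(t)|$. We check that $r_i^2\le9\mu_i(J)$. If $r_i<3a$, then $\mu_i(J)\ge ar_i\ge r_i^2/3$. Otherwise there is $c=2^ka$ with $k\ge0$ and $r_i/6<c\le r_i/3$, and then $\mu_i(J)\ge c(r_i-2c)\ge r_i^2/9$. Thus the vector $r=(r_i)$ satisfies
$$|r|\le h/a,\qquad|r|\le3\sqrt h,\qquad|r|\le2b\sqrt m. \tag{2.12}$$
The first and third of these bounds give
$$\int_0^{a^2}\Phi(h)\frac{dh}{h^2}\le\ell,\qquad\int_{mb^2}^\infty\Phi(h)\frac{dh}{h^2}\le4\ell. \tag{2.13}$$

For the remaining values of $h$ put $c_-=\Lambda^{-1}\sqrt{h/m}$ and $c_+=\frac32\sqrt h$. Since $\Lambda>1$, we have $c_-<c_+$. The second bound in (2.12) shows that $r_i\le2c_+$ and $\sum_i r_i\le3\sqrt{mh}$. Hence (2.3) implies
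$$|r|^2\le4c_-\sum_ir_i+4\sum_i\int_{c_-}^{c_+}(r_i-2c)_+\,dc\le\frac{12h}\Lambda+4\sum_i\int_{c_-}^{c_+}(r_i-2c)_+\,dc .$$
Moreover,
$$\int_0^\ell(r_i-2c)_+\,dt\le\int_0^\ell|z_i^c(t+h)-z_i^c(t)|\,dt\le h\operatorname{var}(z_i^c).$$
It follows that
$$\Phi(h)\le\frac{12h\ell}\Lambda+4h\int_{c_-}^{c_+}H(c)\,dc .$$
We have $\int_{a^2}^{mb^2}dh/h=\Lambda$. For fixed $c$, the condition $c_-\le c\le c_+$ means that $\frac49c^2\le h\le m\Lambda^2c^2$. So Fubini's theorem gives
$$\int_{a^2}^{mb^2}\Phi(h)\frac{dh}{h^2}\le12\ell+4S\log\frac{9m\Lambda^2}4. \tag{2.14}$$
Combining (2.11), (2.13) and (2.14) we obtain
$$|[A\mathbf x,\mathbf y]|\le\frac2\pi\,S\log\frac{9n\Lambda^2}2+\frac{17}{2\pi}(W+3S).$$
This proves Lemma 2.8, and with it Theorem 2.5. □

**Corollary 2.9.** If $\liminf_n d_n(X)/\log n<2/\pi$, then $X$ is superreflexive. On the other hand, there is a space $X$ with $\lim_n d_n(X)/\log n=2/\pi$ which fails the Radon–Nikodým property.

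**Proof.** The first assertion follows from Propositions 1.2 and 1.3.i. For the second take $X=V^*$. Since $h_n(V^*)=h_n(V)$, Proposition 1.2 shows that (2.5) also holds for $V^*$. A non-separable dual of a separable space fails the Radon–Nikodým property [St]. □

**Remark.** The optimal constant is also $2/\pi$ for complex spaces. The lower bound is unchanged, since $h_n\le d_n$ remains true with complex subspaces and distances. For the upper bound, norm $V\oplus iV$ by
$$\|x+iy\|^2=\frac1\pi\int_0^{2\pi}\|x\cos\theta-y\sin\theta\|^2d\theta.$$
As a real space this is a subspace of $L^2(V)$, and $h_n(L^2(V))=h_n(V)$. Apply Proposition 1.2 to a complex $n$-dimensional subspace, viewed as a real space of dimension $2n$. Averaging the square of the resulting Euclidean norm over the unimodular scalars produces a Hermitian norm with the same bounds.

**Problem.** Is there a non-reflexive space $X$ with $d_n(X)\le\frac2\pi\log n+O(1)$?
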